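\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{maincor}[main]{Corollary}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{remark}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Que}{Question}

\def\cD{{\mathcal D}}
\def\cV{{\mathcal V}}
\def\cL{{\mathcal L}}
\def\R{{\mathbb R}}
\def\id{\mathrm{id}}
\def\vol{\operatorname{vol}}

\begin{document}

\title[Local constancy of topological entropy]
{Local constancy of topological entropy \\ for discretized Anosov flows}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We determine where the topological entropy is locally constant among the discretizations of transitive Anosov flows, a class containing a $C^1$ neighborhood of each of their time-one maps. This happens exactly at the diffeomorphisms which are not chain transitive, and there the entropy is the logarithm of an algebraic integer. As a consequence we answer a question of Buzzi, Fisher and Tahzibi, and a question of Buzzi, Crovisier and Fisher.
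\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the local constancy of the topological entropy for partially hyperbolic diffeomorphisms with one-dimensional center. We decide when it holds near the time-one map of a transitive Anosov flow, and more generally for discretized Anosov flows (the definitions are given below). Our main result is the following criterion.

\begin{main}\label{t.A}
Let $f$ be a $C^1$ discretized Anosov flow on a closed connected manifold $M$, with transitive center flow. The topological entropy is constant on a $C^1$ neighborhood of $f$ if and only if $f$ is not chain transitive.
\end{main}

Local constancy of the topological entropy $h$ is a weak form of structural stability which often survives the loss of hyperbolicity. Hua, Saghin and Xia \cite{HSX} proved it when the center is one-dimensional and the strong foliations stably carry unique nontrivial homology classes. It also holds for many deformations of Anosov diffeomorphisms \cite{BFSV,U,BF,PRV}. In the opposite direction, Buzzi, Crovisier and Fisher \cite{BCF} showed that the entropy is nowhere locally constant among the conservative diffeomorphisms which robustly have no dominated splitting. There the variation comes from homoclinic tangencies.

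Perturbations of time-one maps of Anosov flows belong to neither group, since they are isotopic to the identity and far from tangencies. Saghin and Yang \cite{SY} proved that the entropy is continuous on a neighborhood of the time-one map; continuity at the time-one map itself was known earlier (see \cite{HZ}). Changing the time changes the entropy of that map. But a typical perturbation does not embed in a flow, so the entropy might still be locally constant on a dense open set, as the rotation number of circle diffeomorphisms is.

Recall that a diffeomorphism $f$ is \emph{partially hyperbolic} if it has a dominated splitting $TM=E^s\oplus E^c\oplus E^u$ with $E^s\neq0$ uniformly contracted and $E^u\ne0$ uniformly expanded. It is a \emph{discretized Anosov flow} if moreover $\dim E^c=1$ and
$$f(x)=\varphi_{\tau(x)}(x),$$
where $\tau>0$ is continuous and $\varphi$ is a continuous flow moving with unit speed along curves tangent to $E^c$. We call $\varphi$ the \emph{center flow}, and we say that it is \emph{transitive} if some orbit is dense both in the past and in the future. We denote by $\cD$ the set of $C^1$ discretized Anosov flows with transitive center flow. This set is $C^1$ open and contains the time-one map of every transitive Anosov flow. The \emph{flow-type} diffeomorphisms of \cite{BFT} are the same as the discretized Anosov flows \cite{Ma}.

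A diffeomorphism is \emph{chain transitive} if any two points are joined by an $\eta$-pseudo-orbit for every $\eta>0$. This fails exactly when there is a \emph{trapping region}, that is, a nonempty open set $U\ne M$ with $f(\overline U)\subset U$. Both cases occur on open subsets of $\cD$ \cite{BD,BG}.

We are motivated by two questions.

\begin{Que}[{Buzzi, Fisher, Tahzibi \cite[Question 5]{BFT}}]\label{q.1}
Let $f$ be a flow-type diffeomorphism whose strong foliations are robustly minimal. Does every strong leaf have volume growth $h(f)$? Is there a homological interpretation of $h(f)$? Can the entropy be made locally constant by an arbitrarily small perturbation?
\end{Que}

\begin{Que}[{Buzzi, Crovisier, Fisher \cite[Section 1.2]{BCF}}]\label{q.2}
Let $f$ be a $C^1$ generic conservative diffeomorphism with a dominated splitting, whose tail entropy is smaller than $h(f)$. Is the topological entropy constant near $f$?
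\end{Que}

The perturbations which change the entropy are explicit and smooth. We call a vector field \emph{positive} for $f\in\cD$ if it is everywhere transverse to $E^s\oplus E^u$ and points to the same side as the center flow. Smooth positive vector fields always exist.

\begin{main}\label{t.B}
Let $f\in\cD$, let $X_t$ be the flow of a smooth positive vector field, and let $f_t=X_t\circ f$. On an open interval around $0$ the function $t\mapsto h(f_t)$ is continuous and nondecreasing. It is constant near a parameter $t$ of this interval if and only if $f_t$ is not chain transitive.
\end{main}

Where the entropy is locally constant, it is homological.

\begin{main}\label{t.C}
If $f\in\cD$ is not chain transitive, then $e^{h(f)}$ is an algebraic integer. If moreover $E^s$ and $E^u$ are orientable and $U$ is a trapping region with smooth boundary, then $e^{h(f)}$ is an eigenvalue of $f_*$ on $H_{\dim E^u}(U;\R)$.
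\end{main}

\begin{maincor}\label{c.D}
Let $1\le r\le\infty$, and let $\cV$ be one of the following spaces, with the $C^r$ topology:
\begin{enumerate}
\item an open set of discretized Anosov flows with minimal strong unstable foliation, or any open set of chain transitive elements of $\cD$;
\item the volume preserving $C^r$ diffeomorphisms in a small $C^1$ neighborhood of the time-one map of a smooth volume preserving Anosov flow.
\end{enumerate}
Then the values of the entropy on any nonempty open subset of $\cV$ contain a nontrivial interval. The level sets of the entropy are nowhere dense, and $e^{h}$ is transcendental on a residual subset of $\cV$.
\end{maincor}

In case (2) the tail entropy vanishes \cite{LVY} and $h>0$, so the answer to Question \ref{q.2} is negative. Case (1) gives a negative answer to the last part of Question \ref{q.1}. It also shows that, in the setting of that question, $e^h$ is generically not an eigenvalue of any integer matrix, so that a formula as in Theorem \ref{t.C} is impossible.

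The first part of Question \ref{q.1} has a positive answer for every $f\in\cD$, by Proposition \ref{p.growth}. This part is close to earlier work. Uniform growth of unstable disks is the main step of \cite{SY}. Margulis measures were built in \cite{BFT} for $C^2$ flow-type maps with minimal foliations. Growth with uniform multiplicative constants is obtained by Buzzi, Shi, Yang and Yang \cite{BSYY} near time-one maps of geodesic flows of negatively curved surfaces.

Our proof rests on the main idea of Saghin and Yang \cite{SY}: since center segments stay bounded under iteration, all unstable disks expand at the same rate, and a finite-time estimate which holds on every disk can be iterated. They use this to show that the entropy cannot drop much. We use it to show that the entropy must rise. We weigh an unstable disk by the Margulis measure of the part of its center-unstable leaf lying behind it. A push along the center can only increase this weight. Chain transitivity forces a definite increase on every disk after a bounded time, and uniform growth turns this into a gain of entropy.

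The push along a positive vector field is taken from Gan and Shi \cite{GS}. The homological argument is in the spirit of Ruelle and Sullivan \cite{RS} and Shub and Williams \cite{SW}. The resulting picture is modelled on mode locking for circle maps and on Johnson's theorem for linear cocycles \cite{J}.

Section 2 contains the preliminaries, including the uniform growth of unstable disks. Theorems \ref{t.A} and \ref{t.B} and Corollary \ref{c.D} are proved in Section 3, and Theorem \ref{t.C} in the Appendix.

\section{Definitions and preliminary results}

\subsection{Discretized Anosov flows and their perturbations}

Fix $f=\varphi_\tau\in\cD$. Note that $f^{-1}\in\cD$, with the reversed center flow. We use a smooth metric for which $\|Df|_{E^s}\|<\kappa$ and $\|Df^{-1}|_{E^u}\|<\kappa$ with $\kappa<1$. These bounds persist under $C^1$ small perturbations.

By Martinchich \cite{Ma}, every discretized Anosov flow is dynamically coherent and plaque expansive, and its center flow is a topological Anosov flow with weak foliations $W^{cs}$ and $W^{cu}$. For $*=s,u,c,cs,cu$ we write $W^*_r(x)$ for the open ball of radius $r$ in the leaf $W^*(x)$.

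The \emph{fundamental segment} of $x$ is $[x,f(x)]=\{\varphi_t(x):0\le t\le\tau(x)\}$. The map $f$ sends fundamental segments to fundamental segments. Hence the iterates of a center segment of length at most $\min\tau$ have length at most $\max\tau$.

The following lemma is a variant of \cite[Proposition 2.11]{SY}.

\begin{Lem}\label{l.meets}
Let $Z$ be a nonempty compact invariant set which is saturated by stable leaves, or by unstable leaves. Then $Z$ meets every fundamental segment.
\end{Lem}

\begin{proof}
Passing to $f^{-1}$ if necessary, assume that $Z$ is saturated by stable leaves. The set $Y=\bigcup_{z\in Z}[z,f(z)]$ is compact, and it is the union of the center leaves which meet $Z$.

Let $p\in Y$ and $q\in W^s(p)$. Each $f^n(p)$ is joined to $Z$ by a center segment of length at most $\max\tau$. For large $n$, the stable holonomy inside the center-stable leaf carries this segment to a center segment joining $f^n(q)$ to $Z$. So $q\in Y$, and $Y$ is saturated by center-stable leaves.

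It follows that $\bigcup_{y\in Y}W^u_1(y)$ is a neighborhood of $Y$. It therefore contains a point $q$ whose negative $\varphi$-orbit is dense. We have $d(f^{-n}(q),Y)\to0$. Since $Y$ is $\varphi$-invariant and $\tau$ is bounded, $d(\varphi_{-t}(q),Y)\to0$ as $t\to+\infty$. Thus $Y=M$. Finally, $W^c(x)$ is the union of the iterates of $[x,f(x)]$, and $Z$ is invariant.
\end{proof}

We use the stability of the center foliation in the following form.

\begin{Prop}[{\cite[Theorem 7.1]{HPS}; see also \cite{PSW,Ma}}]\label{p.HPS}
Let $N$ be a smooth bundle close to $E^s\oplus E^u$. Every $g$ which is $C^1$ close enough to $f$ belongs to $\cD$, and there is a homeomorphism $k(x)=\exp_x v(x)$, with $v$ a continuous section of $N$, such that:
\begin{itemize}
\item $k$ maps the oriented center leaves and the center-unstable leaves of $f$ to those of $g$;
\item $G=k^{-1}gk$ has the form $G(x)=\varphi_{\sigma_G(x)}(x)$, with $\sigma_G>0$ continuous;
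\item $v\to0$ and $\sigma_G\to\tau$ uniformly as $g\to f$.
\end{itemize}
\end{Prop}

The assertion about center-unstable leaves holds for any orbit equivalence of topological Anosov flows, because a local weak unstable plaque is characterized by the closeness of negative half-orbits, up to reparametrization.

\begin{Def}
A map $G=k^{-1}gk$ as above is called a \emph{model} of $g$. We regard $f$ as a model of itself. The \emph{unstable leaves} of $G$ are the preimages under $k$ of those of $g$, and its \emph{unstable balls} are the sets $B_G(x,r)=k^{-1}(W^u_r(k(x),g))$.
\end{Def}

Of course $h(G)=h(g)$. By compactness, $k^{\pm1}$ and the maps $\varphi_t$, for $t$ bounded, are uniformly continuous along center-unstable leaves. So the local product structure of $g$ gives the following. If $\Gamma$ is an unstable leaf of $G$, then
$$\iota:\Gamma\times\R\to M,\qquad \iota(y,t)=\varphi_t(y),$$
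is a local homeomorphism into a center-unstable leaf of $f$. There is $\delta>0$ such that $\iota$ is injective on every $B_G(x,\delta)\times[t,t+\delta]$. Given $\epsilon,T>0$ there is $r>0$ such that
\begin{equation}\label{e.open}
W^{cu}_r(\varphi_t(x))\subset\iota\big(B_G(x,\epsilon)\times(t-\epsilon,t+\epsilon)\big)
\quad\text{for all }x\in M,\ |t|\le T.
\end{equation}

Every element $P$ of the group generated by the models has the form $P(x)=\varphi_{\sigma_P(x)}(x)$. The continuous function $\sigma_P$ is unique because non-closed orbits are dense, and $\sigma_{PQ}=\sigma_Q+\sigma_P\circ Q$. On each parametrized orbit, $P$ acts by $t\mapsto t+\sigma_P(\varphi_t(x))$. This map is locally injective and has bounded displacement, so it is an increasing homeomorphism of $\R$.

We write $P\le Q$ if $\sigma_P\le\sigma_Q$, and $P<Q$ if $\sigma_P<\sigma_Q$ everywhere. These relations are preserved by composition on either side.

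The next lemma says that a smooth push is seen as a push in the model. The argument follows \cite{GS}.

\begin{Lem}\label{l.push}
Let $X$ be a smooth positive vector field. For a suitable choice of $N$:
\begin{enumerate}
\item there is $C>0$ such that $\|\sigma_G-\tau\|\le C\,d_{C^0}(f,g)$ for all $g$ which are $C^1$ close to $f$;
\item the models $F_t$ of $X_t\circ f$ satisfy $F_{-t}<f<F_t$ for all small $t>0$.
\end{enumerate}
\end{Lem}

\begin{proof}
Choose $N$ so that its vectors satisfy $|v^c|\le\theta(|v^s|+|v^u|)$, where $\theta\in(0,1)$ will be fixed at the end. Put $e=\sigma_G-\tau$ and $w(x)=\exp_{f(x)}^{-1}g(x)$. With sup norms, let $d=\|w\|=d_{C^0}(f,g)$ and $\Delta=\|v\|+\|e\|+d$. Let $V$ be the unit vector field generating $\varphi$.

We have $G(x)=\varphi_{e(x)}(f(x))$. In the exponential chart at $f(x)$, the identity $gk=kG$ reads
$$w(x)+Df\,v(x)=e(x)V(f(x))+v(G(x))+o(\Delta).$$
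Here $v(G(x))$ is moved to $f(x)$ by parallel transport, and the error is uniform in $x$ as $g\to f$ in the $C^1$ topology. The splitting is continuous, so this transport commutes with the projections up to $o(\Delta)$.

Taking stable and unstable components, and using that $G$ is a bijection, we obtain
$$(1-\kappa)\|v^s\|\le C_0d+o(\Delta),\qquad(1-\kappa)\|v^u\|\le C_0d+o(\Delta).$$
If $w^c(x)$ is the coefficient of $V$ in $w(x)$, the center component then gives
$$|e(x)-w^c(x)|\le C_1\theta d+o(\Delta).$$
The constants $C_0$ and $C_1$ do not depend on $\theta$. Together these inequalities give $\Delta=O(d)$, which proves (1).

For $g=X_t\circ f$ we have $d\le\|X\|\,|t|$ and $w^c(x)=tX^c(f(x))+o(t)$, with $\min X^c>0$. If $C_1\theta\|X\|<\frac12\min X^c$, then $e$ has everywhere the sign of $t$, for small $t\neq0$.
\end{proof}

\subsection{Transverse measures and topological entropy}

Center-unstable leaves are transversals to the stable foliation. So a holonomy invariant transverse measure for $W^s$ defines a Radon measure on each of them.

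\begin{Prop}\label{p.measure}
Let $Z$ be a nonempty compact invariant set saturated by stable leaves. There are $\lambda>0$ and a nonzero holonomy invariant transverse measure $m$ for $W^s$, with support $S\subset Z$, such that $m(f(A))=\lambda m(A)$ for every Borel subset $A$ of a center-unstable leaf. Moreover:
\begin{enumerate}
\item[(a)] $\sup_x m(W^{cu}_r(x))<\infty$ for every $r>0$;
\item[(b)] for every $r>0$ there are $c,\rho>0$ such that $m(W^{cu}_r(x))\ge c$ whenever $d(x,S)\le\rho$;
\item[(c)] $S$ meets every fundamental segment.
\end{enumerate}
\end{Prop}

\begin{proof}
A stable ball of radius $R$ is mapped into a unit ball by $O(\log R)$ iterates, so stable leaves have polynomial volume growth. By Plante's theorem \cite{Pl}, the closure of a leaf with subexponential growth supports a nonzero holonomy invariant measure. Hence $Z$ supports one.

Identify a transverse measure with the measure on $M$ obtained by integrating the volume of stable plaques against it. Those supported in $Z$ and of total mass one form a nonempty convex set, compact in the weak$^*$ topology. In these terms, the operator $m\mapsto m\circ f$ is the pull-back by $f$ followed by division by the stable Jacobian, which is continuous and positive. After normalization it is a continuous self-map of our convex set. The Schauder--Tychonoff theorem gives a fixed point $m$.

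Property (a) follows from holonomy invariance, using a finite cover by foliation boxes. For (b), each $z\in S$ lies in a foliation box of $W^s$ so small that $W^{cu}_r(x)$ crosses all of its plaques for every $x$ near $z$. The transversal of this box has positive measure, and $S$ is compact. Finally, $S$ is compact, invariant and saturated by stable leaves, so (c) follows from Lemma \ref{l.meets}.
\end{proof}

For a model $F$ of $g$, apply the proposition to $g$, with $Z=M$ unless otherwise stated, and pull the result back by $k$. We obtain $m_F$, $S_F$ and $\lambda_F$, with $m_F(F(A))=\lambda_Fm_F(A)$. By uniform continuity they satisfy (a), (b) and (c), the last one for the segments $[x,F(x)]$.

Let $F$ and $G$ be two models, possibly equal, and let $B$ be a Borel subset of an unstable leaf $\Gamma$ of $G$. The local homeomorphism $\iota$ pulls $m_F$ back to a Radon measure on $\Gamma\times\R$. For $P\le Q$ we define
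$$m_F[B;P,Q]=\iota^*m_F\big(\{(y,t):y\in B,\ \sigma_P(y)\le t<\sigma_Q(y)\}\big).$$
We call the set in braces a \emph{slab}, and we allow $P=-\infty$. This quantity is additive in $B$ and over adjacent slabs, and it is at least the $m_F$-measure of the image of the slab. We also have
\begin{equation}\label{e.rules}
\begin{aligned}
m_F[G(B);P,Q]&=m_F[B;PG,QG],\\
m_F[B;FP,FQ]&=\lambda_F\,m_F[B;P,Q].
\end{aligned}
\end{equation}
The first identity holds because $(y,t)\mapsto(G(y),t-\sigma_G(y))$ does not change $\iota$. The second holds because $(y,t)\mapsto(y,t+\sigma_F(\varphi_t(y)))$ is a lift of $F$.

\begin{Lem}\label{l.balls}
For every $r>0$ there is $C>1$ such that, for all $x\in M$,
$$C^{-1}\le m_F[B_G(x,r);\id,F]\le C.$$
\end{Lem}

\begin{proof}
The slab is covered by a bounded number of sets $B_G(y,\delta)\times[t,t+\delta]$ with $0\le t\le\max\sigma_F$. On each of them $\iota$ is injective, with image of bounded diameter in the leaf. So (a) gives the upper bound.

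By (c) there is a point $z\in S_F\cap[x,F(x)]$. By \eqref{e.open}, the image of the slab over $B_G(x,r)$ between $F^{-1}$ and $F^2$ contains $W^{cu}_{r'}(z)$, with $r'>0$ independent of $x$. By \eqref{e.rules} and (b),
$$(\lambda_F^{-1}+1+\lambda_F)\,m_F[B_G(x,r);\id,F]\ge m_F(W^{cu}_{r'}(z))\ge c.\qedhere$$
\end{proof}

We write $h(f,K)$ for the entropy of a subset $K$, defined by spanning or separated sets. We need the following case of \cite[Proposition 2.15]{SY}. Suppose that $f$ is dynamically coherent with one-dimensional center, and that the iterates of short center segments have bounded length. Then for small $\delta$ each point $x$ has a neighborhood $D$ with $h(f,D)=h(f,W^u_\delta(x))$.

\begin{Prop}\label{p.growth}
In Proposition \ref{p.measure} one always has $\lambda=e^{h(f)}>1$. Given $r,\epsilon>0$ there is $C>1$ such that, for all $x\in M$ and $n\ge0$, both of the following lie in $[C^{-1}e^{nh(f)},Ce^{nh(f)}]$:
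\begin{itemize}
\item the cardinality of any maximal $\epsilon$-separated subset of $f^n(W^u_r(x))$, for the distance of the leaf;
\item the volume of $f^n(W^u_r(x))$.
\end{itemize}
The same estimates hold for stable disks and $f^{-1}$.
\end{Prop}

\begin{proof}
Put $\nu(B)=m[B;\id,f]$. This is a measure on each unstable leaf, and $\nu(f(B))=\lambda\nu(B)$ by \eqref{e.rules}.

Let $E$ be a maximal $\epsilon$-separated subset of $f^n(W^u_r(x))$. The balls of radius $\epsilon$ centered on $E$ cover this set. Those of radius $\epsilon/2$ are disjoint and lie in $f^n(W^u_{r+\epsilon}(x))$. Comparing their $\nu$-measures by means of Lemma \ref{l.balls}, we get $C^{-1}\lambda^n\le\#E\le C\lambda^n$. Unstable balls of a given radius have volume bounded above and below. So the same two families give the volume estimate with $\lambda^n$, where for the lower bound we replace both $r$ and $\epsilon$ by $r/2$. Since $f^n(W^u_r(x))$ contains a ball of radius $\kappa^{-n}r$, the number $\#E$ is unbounded, and so $\lambda>1$.

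If two points of $f^n(W^u_r(x))$ are $\epsilon$-close in the leaf, so are all their preimages. Hence $h(f,W^u_r(x))\le\log\lambda$. The result quoted above, applied to a finite cover of $M$, gives $h(f)\le\log\lambda$.

Conversely, let $\epsilon$ be small and $r<\epsilon/2$. Follow the orbits of two points of $f^{-n}(E)$ up to the first time at which their leaf distance is at least $\epsilon$. That distance is then at most $\|Df\|\epsilon$, so their distance in $M$ is at least $\epsilon/2$. Hence $h(f)\ge\log\lambda$.

The last assertion follows from $h(f^{-1})=h(f)$.
\end{proof}

Applied to the perturbations of $f$, the proposition shows that $\lambda_G=e^{h(G)}$ for every model $G$. It also gives $C>1$, depending on $G$, such that for all $x$ and $n\geq 0$:
\begin{equation}\label{e.pack}
\begin{aligned}
&G^n(B_G(x,2))\text{ contains at least }C^{-1}\lambda_G^n\text{ disjoint balls }B_G(y,1),\\
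&\text{and it is covered by at most }C\lambda_G^n\text{ such balls.}
\end{aligned}
\end{equation}

\section{Proof of Theorems \ref{t.A} and \ref{t.B}}

Let $F$ and $G$ be models. For $B$ contained in an unstable leaf of $G$, we define the \emph{weight}
$$\mu(B)=m_F[B;-\infty,\id]=\sum_{j\ge1}\lambda_F^{-j}\,m_F[B;\id,F].$$
Since $\lambda_F>1$, Lemma \ref{l.balls} shows that the weights of the balls of a given radius are bounded above and below. By \eqref{e.rules},
\begin{equation}\label{e.weight}
m_F[B;-\infty,F^n]=\lambda_F^n\mu(B),\qquad m_F[B;-\infty,G^n]=\mu(G^n(B)).
\end{equation}
Fix a ball $B_0=B_G(x_0,2)$. By \eqref{e.pack} there is $C'>0$ with
\begin{equation}\label{e.upper}
\mu(G^n(B_0))\le C'\lambda_G^n\quad\text{for all }n\ge0.
\end{equation}
Our first step is that the entropy respects the order.

\begin{Lem}\label{l.monotone}
If $F^n\le G^p$ for some $n,p\ge1$, then $n\,h(F)\le p\,h(G)$.
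\end{Lem}

\begin{proof}
We have $F^{nj}\le G^{pj}$ for all $j\geq1$. By \eqref{e.weight} and \eqref{e.upper},
$$\lambda_F^{nj}\mu(B_0)\le\mu(G^{pj}(B_0))\le C'\lambda_G^{pj}.$$
Take logarithms, divide by $j$ and let $j\to\infty$.
\end{proof}

This gives a quantitative form, on $\cD$, of the continuity theorem of \cite{SY}.

\begin{Cor}\label{c.cont}
There is $C>0$ such that $|h(g)-h(f)|\le C/|\log d_{C^0}(f,g)|$ for all $g\ne f$ in a $C^1$ neighborhood of $f$.
\end{Cor}

\begin{proof}
Let $L=\max\{2,\|Df\|\}$. The action of $f$ on each parametrized orbit is $L$-Lipschitz, so $\|\sigma_{G^n}-\sigma_{f^n}\|\le L^n\|\sigma_G-\tau\|$. If $n\ge2$ and the right side is at most $\min\tau$, then $f^{n-1}\le G^n\le f^{n+1}$. In that case Lemma \ref{l.monotone} gives $|h(g)-h(f)|\le h(f)/n$. By Lemma \ref{l.push}(1), we can take $n$ comparable to $|\log d_{C^0}(f,g)|$.
\end{proof}

The strict inequality will come from the next lemma, which is the heart of the proof.

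\begin{Lem}\label{l.main}
Suppose that $f$ is chain transitive and that $F<f<G$. There are $c>0$ and $n_0\ge1$ such that
$$m_F[B_G(x,1);F^{n_0},G^{n_0}]\ge c\quad\text{for every }x\in M.$$
\end{Lem}

Here is the plan. Chain transitivity provides a pseudo-orbit of bounded length from $x$ to the support of $m_F$. We remove its stable jumps by going forward, and its unstable jumps by going backward, as in central shadowing \cite{KT}. What remains is a pseudo-orbit inside one center leaf, which is caught between an orbit of $F$ and an orbit of $G$. Its endpoint can be prescribed in a center-unstable ball of fixed size, and this ball has definite measure.

\begin{proof}
Choose $\epsilon>0$ with $\sigma_F+\epsilon\le\tau\le\sigma_G-\epsilon$. A \emph{center $\epsilon$-chain} is a sequence $y_0,\dots,y_n$ with $y_{j+1}=\varphi_{e_j}(f(y_j))$ and $|e_j|<\epsilon$. Since $F$ and $G$ are increasing along orbits, induction on $n\geq1$ shows that such a chain satisfies
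\begin{equation}\label{e.between}
y_n=\varphi_T(y_0)\quad\text{with}\quad\sigma_{F^n}(y_0)<T<\sigma_{G^n}(y_0).
\end{equation}

We now choose some constants, in the following order. All of them are uniform in the points involved.

\smallskip
(i) There is $\rho>0$ such that, for every $y\in W^u_\rho(x)$, some $y'\in B_G(x,1)$ satisfies $f(y)=\varphi_e(f(y'))$ with $|e|<\epsilon/2$. This follows from \eqref{e.open} with $t=0$ and the uniform continuity of $f$ along center leaves.

\smallskip
(ii) There is $r>0$ such that, if $z'\in W^{cu}_{2r}(f(z))$ and $y'\in W^u_\rho(z')$, then $y'=\varphi_e(f(y))$ for some $y\in W^u_\rho(z)$ and $|e|<\epsilon/2$. Indeed, for small $r$ the point $y'$ is close to $W^u_\rho(f(z))$ inside the center-unstable leaf. So a short center segment joins it to the larger disk $W^u_{\rho/\kappa}(f(z))$, which is contained in $f(W^u_\rho(z))$.

\smallskip
(iii) By (b), there are $c,\rho'>0$ such that $m_F(W^{cu}_r(z))\ge c$ whenever $d(z,S_F)\le\rho'$.

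\smallskip
(iv) There is $\eta>0$ such that, if $d(f(x),x')<\eta$ and $z\in W^s_{\rho'}(x)$, then $W^s_{\rho'}(x')$ meets $W^{cu}_r(f(z))$. Indeed, $f(z)\in W^s_{\kappa\rho'}(f(x))$, and the stable foliation is continuous and transverse to $W^{cu}$.

\smallskip
Fix $p\in S_F$. By chain transitivity and compactness there is $n_0$ such that every $x\in M$ is the starting point of an $\eta$-pseudo-orbit $x=x_0,\dots,x_n=p$ of $f$ with $1\le n\le n_0$. Put $z_0=x$, and use (iv) to choose successively
$$z_{j+1}\in W^s_{\rho'}(x_{j+1})\cap W^{cu}_r(f(z_j)),\qquad 0\le j<n.$$
Then $d(z_n,S_F)\le\rho'$, so $m_F(W^{cu}_r(z_n))\ge c$ by (iii).

Let $w\in W^{cu}_r(z_n)$ be arbitrary, so that $w\in W^{cu}_{2r}(f(z_{n-1}))$. Put $y_n=w$, and apply (ii) backward along the sequence $z_0,\dots,z_{n-1},w$. We obtain a center $\epsilon/2$-chain $y_0,\dots,y_n$ with $y_j\in W^u_\rho(z_j)$ for $j<n$. By (i) we may replace $y_0$ by a point of $B=B_G(x,1)$ and still have a center $\epsilon$-chain. By \eqref{e.between}, $w$ lies in the image of the slab over $B$ between $F^n$ and $G^n$. Since $w$ was arbitrary,
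$$m_F[B;F^n,G^n]\ge m_F(W^{cu}_r(z_n))\ge c.$$
Finally, for every $j\geq1$,
$$m_F[B;F^{j+1},G^{j+1}]\ge m_F[B;F^{j+1},FG^j]=\lambda_F\,m_F[B;F^j,G^j].$$
As $\lambda_F>1$, the lower bound $c$ persists up to time $n_0$.
\end{proof}

Since the gain is available on every unstable ball, uniform growth allows us to accumulate it.

\begin{Cor}\label{c.strict}
If $f$ is chain transitive and $F<f<G$, then $h(F)<h(G)$.
\end{Cor}

\begin{proof}
Let $a_n=\mu(G^n(B_0))$. By \eqref{e.weight} and additivity,
$$a_{n+n_0}=\lambda_F^{n_0}a_n+m_F[G^n(B_0);F^{n_0},G^{n_0}].$$
By \eqref{e.pack} and Lemma \ref{l.main}, the last term is at least $cC^{-1}\lambda_G^n$.

We know from Lemma \ref{l.monotone} that $\lambda_F\le\lambda_G$. If both were equal to $\lambda$, then $a_n/\lambda^n$ would increase by at least $cC^{-1}\lambda^{-n_0}$ every $n_0$ steps. This contradicts \eqref{e.upper}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t.A}]
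If $f$ is chain transitive, take a smooth positive vector field $X$. Lemma \ref{l.push}(2) and Corollary \ref{c.strict} give
\begin{equation}\label{e.strict}
h(X_{-t}\circ f)<h(X_t\circ f)\quad\text{for all small }t>0.
\end{equation}
So the entropy is not constant near $f$.

Suppose now that $f$ has a trapping region $U$, and let
$$A=\bigcap_{n\ge0}f^n(\overline U),\qquad R=\bigcap_{n\ge0}f^{-n}(M\setminus U).$$
These are nonempty compact invariant sets, with $A\subset U$ and $R\cap\overline U=\emptyset$. The attractor $A$ is saturated by unstable leaves, and the repeller $R$ by stable leaves. By Lemma \ref{l.meets}, each of them meets every fundamental segment.

Choose $\epsilon>0$ with $\varphi_{[-\epsilon,\epsilon]}(f(\overline U))\subset U$. Let $g$ be so close to $f$ that its model satisfies $\|\sigma_G-\tau\|<\epsilon$. For $a\in A$, let $I_n$ be the set of points $\varphi_t(a)$ with $t$ between $\sigma_{f^n}(a)$ and $\sigma_{G^n}(a)$. Then $I_0=\{a\}$ and $I_{n+1}\subset\varphi_{[-\epsilon,\epsilon]}(f(I_n))$, so $I_n\subset U$ for all $n\geq0$. Thus $I_n$ misses $R$ and contains no fundamental segment. Therefore
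$$\sigma_{f^{n-1}}(a)<\sigma_{G^n}(a)<\sigma_{f^{n+1}}(a).$$

For any $x\in M$, both $[f^{-1}(x),x]$ and $[x,f(x)]$ contain a point of $A$. By monotonicity along orbits we get $f^{n-2}\le G^n\le f^{n+2}$. For $n\ge3$, Lemma \ref{l.monotone} gives
$$(n-2)h(f)\le n\,h(g)\le(n+2)h(f).$$
Letting $n\to\infty$, we conclude that $h(g)=h(f)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t.B}]
For $t$ in an open interval around $0$, the map $f_t$ belongs to $\cD$ and $X$ is positive for $f_t$. Since $f_{t+s}=X_s\circ f_t$, all the results above apply with $f_t$ in place of $f$.

Corollary \ref{c.cont} gives continuity. Lemmas \ref{l.push}(2) and \ref{l.monotone} give $h(f_{t-s})\le h(f_t)\le h(f_{t+s})$ for every $t$ and all sufficiently small $s>0$, so the function is nondecreasing. The last assertion follows from Theorem \ref{t.A} and \eqref{e.strict}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c.D}]
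A diffeomorphism with minimal unstable foliation is transitive, because large unstable balls are arbitrarily dense. If it is a discretized Anosov flow, then its center flow is transitive too. So in case (1) all the maps of $\cV$ are chain transitive elements of $\cD$. Take any smooth positive vector field $X$ for a given $f\in\cV$.

In case (2) the Anosov flow is transitive, so $\cV\subset\cD$. The maps of $\cV$ are chain transitive, because they preserve volume and $M$ is connected. Take for $X$ the generator of the Anosov flow, which is divergence free and positive for all maps near the time-one map.

In both cases $f_t=X_t\circ f$ is a continuous path in $\cV$ for small $|t|$. By Theorem \ref{t.B}, the entropy is continuous and strictly increasing along it. This gives the first assertion. The level sets are closed by Corollary \ref{c.cont}, so they are nowhere dense. Only countably many of them correspond to algebraic values of $e^h$.
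\end{proof}

\section{Appendix: the entropy in the presence of a trapping region}

Here we prove Theorem \ref{t.C}. Any trapping region can be shrunk to one with smooth boundary. Let $U$ be such a region, so that $H_*(U;\mathbb Z)$ is finitely generated, and let $A$ and $R$ be as in Section 3. Put $\lambda=e^{h(f)}$, $u=\dim E^u$ and $s=\dim E^s$.

Assume first that $E^s$ and $E^u$ are oriented. Then $f$ preserves these orientations. Indeed, for an unstable leaf $\Gamma$, the lift $(y,t)\mapsto(y,t+\tau(\varphi_t(y)))$ of $f$ preserves the orientation of $\Gamma\times\R$. So $f$ preserves the orientation of $E^c\oplus E^u$, hence that of $E^u$, and the same argument applies to $E^s$.

Apply Propositions \ref{p.measure} and \ref{p.growth} to $(f,R)$ and to $(f^{-1},A)$. We obtain a transverse measure $m$ for $W^s$, with support $S\subset R$, and a transverse measure for $W^u$ supported in $A$. Integration over oriented plaques defines closed currents $C^s$ and $C^u$ \cite{RS}, of dimensions $s$ and $u$, with
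$$f_*C^s=\lambda^{-1}C^s,\qquad f_*C^u=\lambda C^u.$$
The current $C^u$ has compact support in $U$, so it defines a class in $H_u(U;\R)$. We must show that this class is not zero. The reason is that $C^u$ is linked with $C^s$, and we make this precise with a differential form.

\begin{Lem}\label{l.form}
There is a smooth $u$-form $\omega$ on $M$ which is closed on $U$ and whose restriction to $E^u$ vanishes nowhere.
\end{Lem}

\begin{proof}
We sweep $C^s$ along fundamental segments. Let
$$\cL=\{(y,t):y\in R,\ 0\le t\le\tau(y)\},\qquad\iota(y,t)=\varphi_t(y).$$
For each stable leaf $\Gamma\subset R$, the map $\iota$ is a local homeomorphism from $\Gamma\times\R$ to a center-stable leaf. We use it to pull back the $C^1$ structure and the orientation of that leaf. The graphs $t=0$ and $t=\tau(y)$ are mapped to stable leaves, so they are $C^1$ hypersurfaces for this structure. In this way $\cL$ becomes a compact oriented lamination by $C^1$ manifolds with boundary, of dimension $s+1$.

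This lamination has the same transversals and holonomy as $W^s|_R$, so it carries the transverse measure $m$. Let $P$ be the image under $\iota$ of the current of integration over $(\cL,m)$. Stokes' theorem, applied plaque by plaque with a leafwise $C^1$ partition of unity, gives
$$\partial P=\pm(f_*C^s-C^s).$$
In particular $\partial P$ is supported in $R$. Moreover $P=\xi\,\beta$, where $\xi$ is the unit oriented $(s+1)$-vector of $E^s\oplus E^c$ and $\beta$ is a positive measure. The support of $\beta$ is $\bigcup_{z\in S}[z,f(z)]$, which equals $M$ by (c).

We now regularize $P$. Take smooth vector fields $V_1,\dots,V_q$ spanning $TM$ at every point. For $a\in\R^q$, let $\Phi_a$ be the time-one map of $\sum a_iV_i$. Let $\chi\ge0$ be a smooth function supported very close to $0\in\R^q$, with $\chi(0)>0$, and put
$$P'=\int\chi(a)\,(\Phi_a)_*P\,da,\qquad\beta'=\int\chi(a)\,(\Phi_a)_*\beta\,da.$$
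The maps $a\mapsto\Phi_a(x)$ are submersions near $0$. Hence $P'(\alpha)=\int_M\omega\wedge\alpha$ for a smooth $u$-form $\omega$, and $\beta'$ has a smooth density. This density is everywhere positive, because $\beta$ has full support and $\chi(0)>0$. The support of $\partial P'$ is close to $R$, hence disjoint from $\overline U$. So $d\omega=0$ on $U$.

Let $\alpha_0$ be the continuous $(s+1)$-form with kernel $E^u$ and $\alpha_0(\xi)=1$. For $a$ in the support of $\chi$ we have $\alpha_0(D\Phi_a\,\xi)\ge1/2$. Thus, for every continuous function $\psi\ge0$,
$$\int_M\psi\,\omega\wedge\alpha_0=P'(\psi\alpha_0)\ge\frac12\int\psi\,d\beta'.$$
It follows that $\omega\wedge\alpha_0$ vanishes nowhere, which means that $\omega|_{E^u}$ vanishes nowhere.
\end{proof}

Since $M$ is connected, $\omega|_{E^u}$ has constant sign, so $C^u(\omega)\ne0$. Hence $[C^u]$ is a nonzero eigenvector of $f_*$ on $H_u(U;\R)$, with eigenvalue $\lambda$. As $f_*$ is induced by an endomorphism of $H_u(U;\mathbb Z)$, the number $\lambda$ is an algebraic integer.

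In the general case, pass to a connected finite cover on which $E^s$ and $E^u$ are orientable, and lift $f$ by lifting $\varphi$ and $\tau$. The sets $U$, $A$, $R$ and the two transverse measures lift, with the same $\lambda$. The lift of $S$ still meets every fundamental segment. So the argument above applies on the cover and shows that $\lambda$ is an algebraic integer. This proves Theorem \ref{t.C}.

We close with two remarks. First, Theorem \ref{t.C} gives an arithmetic test for recurrence: if $f\in\cD$ and $e^{h(f)}$ is not an algebraic integer, then $f$ is chain transitive. Second, the transitivity of the center flow cannot be dropped from Theorem \ref{t.A}. The time-one map of a non-transitive Anosov flow has a trapping region, and yet its entropy changes with the time.

\end{document}
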